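\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{que}[prop]{Question}
\newtheorem{defn}[prop]{Definition}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\numberwithin{equation}{section}

\title[Alpha invariants of very general hypersurfaces]{Alpha invariants of very general hypersurfaces of arbitrary degree}
\author{Claude}
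\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $\alpha$-invariant of the hyperplane class on a very general hypersurface of any dimension $n$ and any degree $d$, up to a factor of at most $3$. It equals $1$ for $d\le\left(\frac{n-1}{2}\right)^{n-1}$ and is less than $1$ for $d>n^n$. The value $1$ was previously known for $d\le(2-\epsilon)n$. We prove a similar result for complete intersections, and give applications to Seshadri constants at arbitrary points, to birational superrigidity, and to the sharpness of Tian's criterion.
\end{abstract}

\maketitle

\section{Introduction}

The $\alpha$-invariant of a polarized variety measures the worst singularities of the divisors in the given class. By Tian's criterion \cite{Tia87,OS12}, an $n$-dimensional Fano variety is K-stable if the $\alpha$-invariant of its anticanonical class exceeds $\frac n{n+1}$. Other polarizations enter through adjunction. They are harder to treat, since there is in general no bound on the degrees of the divisors that have to be tested.

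\begin{defn}
Let $X$ be a smooth complex projective variety and let $H$ be an ample divisor on it. The \emph{$\alpha$-invariant}, or \emph{global log canonical threshold}, of $H$ is
\[
\lct(X;|H|_\bQ):=\inf\{\lct(X;D)\mid 0\le D\sim_\bQ H\}.
\]
If $X$ is Fano we put $\alpha(X):=\lct(X;|{-K_X}|_\bQ)$.
\end{defn}

From now on $H$ is the hyperplane class. For hypersurfaces the following is known.

\begin{thm}[\cite{Che01,Puk05,LZ22}]\label{thm:known}
Let $X\subset\bP^{n+1}$ be a smooth hypersurface of degree $d$. Then $\lct(X;|H|_\bQ)=1$ in each of the following cases:
\begin{enumerate}
\item $d\le n$;
\item $d=n+1\ge6$ and $X$ is general;
\item $d\le(2-\epsilon)n$ for a fixed $\epsilon>0$, $n\gg0$, and $X$ is general.
\end{enumerate}
\end{thm}

Part (3) was obtained by Liu and Zhuang in their work on the sharpness of Tian's criterion. Like part (2), it is proved with Pukhlikov's hypertangent divisors. For large $d$ that method gives a lower bound of order $n/d$, whereas a dimension count gives the upper bound $nd^{-1/n}$. Our main result is that the dimension count is right up to an absolute constant, in every dimension and degree.

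\begin{thm}\label{thm:main}
Let $X\subset\bP^{n+1}$ be a very general hypersurface of dimension $n\ge2$ and degree $d\ge2$. Then
\[
\min\left\{1,\left(\tfrac{n-1}2\right)^{\frac{n-1}n}d^{-1/n}\right\}\le\lct(X;|H|_\bQ)\le\min\left\{1,nd^{-1/n}\right\}.
\]
In particular, $\lct(X;|H|_\bQ)=1$ if $d\le\left(\frac{n-1}2\right)^{n-1}$, and $\lct(X;|H|_\bQ)<1$ if $d>n^n$.
\end{thm}

The ratio of the two bounds is always at most $3$, and it is at most $2+o(1)$ as $n\to\infty$. Throughout, \emph{very general} means that the coefficients of the defining equations are algebraically independent over $\bQ$.

The argument applies to complete intersections, and it also controls canonical thresholds.

\begin{thm}\label{thm:ci}
Let $X\subset\bP^{n+c}$ be a very general complete intersection of dimension $n$, codimension $c$ and degree $d=d_1\cdots d_c$. Assume that $k:=n-c\ge1$.
\begin{enumerate}
\item We have $\lct(X;|H|_\bQ)\ge\min\big\{1,\big((k/3)^k/d\big)^{\frac1{k+1}}\big\}$.
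\item If $k\ge2$ and $d\le\left(\frac{k-1}3\right)^{k-1}$, then $(X,D)$ is canonical for every effective $D\sim_\bQ H$.
\end{enumerate}
\end{thm}

For general Fano complete intersections of index one, the equality $\alpha(X)=1$ was known when $n\ge2c+3$ and $\max d_i\ge8$ \cite{Puk18}. The Calabi--Yau analogue was known when $n\ge2c+3$ and $\max d_i\ge12$ \cite{LZ22}. The codimension is at most $n$ in the first case and $n+1$ in the second. In large dimension we cover asymptotically all codimensions, with no condition on the degrees.

\begin{cor}\label{cor:fano}
There is an integer $n_0$ such that the following hold for complete intersections of dimension $n\ge n_0$ and codimension $c\le n-\frac n{\log n}$.
\begin{enumerate}
\item A general Fano one of index one has $\alpha(X)=1$, and a very general Calabi--Yau one has $\lct(X;|H|_\bQ)=1$.
\item Any product of very general Fano ones of index one is birationally superrigid.
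\end{enumerate}
\end{cor}

Ito \cite{Ito14} showed that the Seshadri constant of a very general hypersurface is at least $\lfloor d^{1/n}\rfloor$ at a very general point. We obtain a bound of the same order at every point.

\begin{thm}\label{thm:seshadri}
Let $X$ be as in Theorem \ref{thm:main}. Then $\frac12(d^{1/n}-1)\le\varepsilon(H;p)\le d^{1/n}$ for every $p\in X$.
\end{thm}

Liu and Zhuang \cite{LZ22} constructed Fano hypersurfaces with $\alpha=\frac n{n+1}$ that are not K-polystable, for $n=4$ and $n\ge7$. The two questions at the end of their paper have since been answered \cite{LZhu26,Un26,Sp27}. Our estimates extend their hypersurface construction to the two missing dimensions.

\begin{cor}\label{cor:sharp}
For every $n\ge4$ there is a hypersurface $X\subset\bP^{n+1}$ of degree $n+1$, with canonical singularities and a single singular point, such that $\alpha(X)=\frac n{n+1}$ and $X$ is not K-polystable.
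\end{cor}

We outline the proof of Theorem \ref{thm:main}. Suppose that a section $s$ of $\cO_X(m)$ vanishes to high order along a valuation $v$. We differentiate $s$ with respect to the coefficients of the equation of $X$. Each derivative raises the degree by at most one, and after $m$ derivatives the base locus is finite. Each derivative also lowers $v$ by at most a number $\lambda(v)$, which may be very close to the log discrepancy of $v$. The main new point is that the volume of $v$ is then large, by exactly the amount that makes up for this loss (Proposition \ref{prop:volume}). B\'ezout's theorem concludes the proof.

Differentiation in parameter directions comes from Ein, K\"uchle and Lazarsfeld \cite{EKL95}. The vector fields that we use are those of Clemens, Voisin and Siu on the universal hypersurface \cite{Cle86,Voi96,Siu04}. We write them in terms of derivations of the field $\bC$, as is customary in differential algebra. Proposition \ref{prop:volume} refines an inequality of de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM04} and is deduced from it.

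We do not find the exact degree at which the $\alpha$-invariant drops below $1$. The method also needs very general equations, so it does not address the conjectured K-stability of all smooth Fano complete intersections other than linear spaces and quadrics (see \cite{CDG26,XZ26}).

\begin{que}
For $n\gg0$, does a very general hypersurface of dimension $n$ and degree at most $n^n$ satisfy $\lct(X;|H|_\bQ)=1$?
\end{que}

Section \ref{sec:prelim} recalls some facts about volumes and multiplicities. Section \ref{sec:local} contains the local results on derivations and valuations. Theorems \ref{thm:main}, \ref{thm:ci} and \ref{thm:seshadri} are proved in Section \ref{sec:global}, and the two corollaries in Section \ref{sec:applications}.

\section{Preliminary}\label{sec:prelim}

\subsection{Notation and conventions}
Varieties are defined over $\bC$. For singularities of pairs we refer to \cite{Kol97}. A \emph{divisorial valuation} over $X$ is a positive multiple of $\ord_F$ for a prime divisor $F$ over $X$. Its log discrepancy is written $A_X(v)$ or $A(v)$. For $X$ smooth, $(X,D)$ is \emph{canonical} if $A_X(F)-\ord_F(D)\ge1$ for all exceptional divisors $F$. A \emph{derivation} is only assumed to be $\bQ$-linear, whereas a \emph{vector field} is $\bC$-linear.

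\subsection{Volumes of valuations}
Let $p$ be a closed point of a smooth variety $V$ of dimension $n$, and let $v$ be a divisorial valuation centered at $p$. Put
\[
\fa_t(v):=\{g\in\cO_{V,p}\mid v(g)\ge t\},\qquad \vol(v):=\lim_{t\to\infty}\frac{\ell(\cO_{V,p}/\fa_t(v))}{t^n/n!}.
\]

\begin{lem}\label{lem:basic}
With this notation, the following hold.
\begin{enumerate}
\item For $t>0$ we have $\ell(\cO_{V,p}/\fa_t(v))\ge\frac1{n!}\big(nt/A(v)\big)^n$.
\item If $g_1,\dots,g_n$ is a system of parameters of $\cO_{V,p}$, then
\[
\ell\big(\cO_{V,p}/(g_1,\dots,g_n)\big)\ge\vol(v)\prod_{i=1}^nv(g_i).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Theorem 1.1]{dFEM04}, a proper ideal $\fa$ of finite colength has colength at least $n^n/(n!\lct(\fa)^n)$. Since $\lct(\fa_t(v))\le A(v)/t$, this gives (1).

For (2) we may assume that $v$ has integer values. Let $b$ be a positive common multiple of the $v(g_i)$, and let $\fq$ be the ideal generated by the elements $g_i^{b/v(g_i)}$. Then $\fq^j\subset\fa_{jb}(v)$ for all $j$, so $e(\fq)\ge b^n\vol(v)$. On the other hand, $e(\fq)$ is the left hand side of (2) multiplied by $\prod_i(b/v(g_i))$.
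\end{proof}

\subsection{Multiplicities on complete intersections}
The next result is due to Pukhlikov for hypersurfaces and to Suzuki in general.

\begin{thm}[{\cite[Proposition 5]{Puk02}, \cite[Proposition 2.1]{Suz17}}]\label{thm:mult}
Let $X\subset\bP^N$ be a smooth complete intersection of codimension $c$, and let $D\sim_\bQ H$ be effective. Then the closed set $\{q\in X\mid\mult_qD>1\}$ has dimension at most $c-1$.
\end{thm}

We will cut this set down to a finite one by hyperplanes through a prescribed point.

\begin{lem}\label{lem:cut}
Let $V\subset\bP^N$ be a smooth variety of dimension $n\ge3$, let $p\in V$, and let $D$ be an effective $\bQ$-divisor on $V$. Put $Z=\{q\mid\mult_qD>1\}$. If $L$ is a general hyperplane through $p$, then $V\cap L$ is a smooth variety not contained in the support of $D$, and
\[
\dim\{q\mid\mult_q(D|_{V\cap L})>1\}\le\max\{\dim Z-1,0\}.
\]
\end{lem}

\begin{proof}
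The first assertion follows from Bertini's theorem. As $L$ contains no positive dimensional component of $Z$, it is enough to show that $\mult_q(D|_{V\cap L})>\mult_qD$ for only finitely many $q$.

At such a point, $T_q(V\cap L)$ is a component of the tangent cone of $D$. For fixed $q$ this forces $L$ to contain one of finitely many $(n-1)$-planes, so $L$ moves in a family of dimension at most $N-n$. The point $q$ lies in the support of $D$. Hence the pairs $(q,L)$ in question form a constructible set of dimension at most $N-1$. This is the dimension of the space of hyperplanes through $p$, so the fiber over a general $L$ is finite.
\end{proof}

\section{Derivations and valuations}\label{sec:local}

In this section $V$ is a smooth variety of dimension $n\ge2$ and $v=\ord_F$ is centered at a closed point $p$. Let $z_1,\dots,z_n\in\cO_{V,p}$ be a regular system of parameters, and let $\partial_1,\dots,\partial_n$ be the dual vector fields.

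In the valuation ring $\cO_v$ choose a uniformizer $t_1$, and units $t_2,\dots,t_n$ whose residues form a transcendence basis of $\bC(F)$. The map $(t_1,\dots,t_n)$ is \'etale at the generic point of $F$. Hence the vector fields
\[
D_1=t_1\frac\partial{\partial t_1},\qquad D_i=\frac\partial{\partial t_i}\quad(2\le i\le n)
\]
preserve each $t_1^j\cO_v$. Let $\omega_1=\rd t_1/t_1$ and $\omega_i=\rd t_i$ for $i\ge2$ be the dual forms. Then
\begin{equation}\label{eq:jacobian}
\rd z_1\wedge\dots\wedge\rd z_n=J\,\omega_1\wedge\dots\wedge\omega_n\quad\text{with}\quad v(J)=A(v).
\end{equation}

\begin{defn}
Write $\partial_i=\sum_jh_{ij}D_j$ with $h_{ij}\in\bC(V)$. We set $\lambda(v):=-\min_{i,j}v(h_{ij})$.
\end{defn}

By construction,
\begin{equation}\label{eq:loss}
v(\partial_ig)\ge v(g)-\lambda(v)\quad\text{for all $g\in\bC(V)$ and all $i$}.
\end{equation}
Taking $g=z_i$ shows that $\lambda(v)>0$. For a monomial valuation, $\lambda(v)$ is the largest weight.

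Our first observation is that \eqref{eq:loss} persists for derivations that act nontrivially on the constants.

\begin{lem}\label{lem:semilinear}
Let $\theta$ be a derivation of $\cO_{V,p}$. Assume that $\theta|_\bC$ is a finite sum $\sum_\nu a_\nu\delta_\nu$, where $a_\nu\in\cO_{V,p}$ and the $\delta_\nu$ are derivations of the field $\bC$. Then $v(\theta g)\ge v(g)-\lambda(v)$ for all $g\in\cO_{V,p}$.
\end{lem}

\begin{proof}
Extend $\delta_\nu$ to a derivation $\tilde\delta_\nu$ of $\bC(V)$ by setting $\tilde\delta_\nu t_i=0$. It preserves $\bC[t_1,\dots,t_n]$. Since $\cO_v$ is a localization of an \'etale algebra over this ring, $\tilde\delta_\nu$ preserves $\cO_v$, and hence each $t_1^j\cO_v$.

The difference $\xi=\theta-\sum a_\nu\tilde\delta_\nu$ is a $\bC$-linear derivation of $\bC(V)$, so $\xi=\sum_i\xi(z_i)\partial_i$. All the coefficients $\xi(z_i)$ lie in $\cO_v$. The lemma now follows from \eqref{eq:loss}.
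\end{proof}

Lemma \ref{lem:basic}(1) gives $\vol(v)\ge(n/A(v))^n$. We need the following improvement, which is an equality for monomial valuations with weights $(a,b,\dots,b)$ and $a\ge b$.

\begin{prop}\label{prop:volume}
Put $A=A(v)$ and $\lambda=\lambda(v)$. Then $\lambda<A$ and
\[
\vol(v)\ge\frac1\lambda\left(\frac{n-1}{A-\lambda}\right)^{n-1}.
\]
\end{prop}

\begin{proof}
After renumbering the $z_i$ we may assume that $\min_jv(h_{nj})=-\lambda$. Let $v'$ be the restriction of $v$ to $\bC(z_1,\dots,z_{n-1})$. It is centered at the origin of $\bA^{n-1}$, and it is divisorial by Abhyankar's inequality. We claim that
\begin{equation}\label{eq:projection}
0<A_{\bA^{n-1}}(v')\le A-\lambda.
\end{equation}

To see this, expand $\omega'=\rd z_1\wedge\dots\wedge\rd z_{n-1}$ in the basis of $(n-1)$-fold wedge products of the $\omega_j$. Up to sign, $\omega'$ is the contraction of \eqref{eq:jacobian} with $\partial_n$. Its coefficients are therefore $\pm Jh_{nj}$, and the least of their values is $A-\lambda$.

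Now apply \eqref{eq:jacobian} to $v'$. This gives
\[
\omega'=J'\,\frac{\rd t_1'}{t_1'}\wedge\rd t_2'\wedge\dots\wedge\rd t_{n-1}'
\]
with $t_i'\in\cO_{v'}\subset\cO_v$ and $v(J')=A_{\bA^{n-1}}(v')$. The $D_j$ do not decrease $v$, so $\rd t_1'/t_1'$ and the $\rd t_i'$ are $\cO_v$-linear combinations of the $\omega_j$. Hence every coefficient of $\omega'$ has value at least $v(J')$. This proves \eqref{eq:projection}.

Fix $t>0$. For each integer $j$ with $0\le j<t/\lambda$, choose a subspace $U_j\subset\bC[z_1,\dots,z_{n-1}]$ complementary to the ideal $\{v'\ge t-j\lambda\}$. Let $g=\sum_{j=0}^lg_jz_n^j$ with $g_j\in U_j$ and $g_l\ne0$. Then $\partial_n^lg=l!\,g_l$, so \eqref{eq:loss} gives
\[
v(g)\le v(g_l)+l\lambda<t.
\]
Thus $\bigoplus_jU_jz_n^j$ injects into $\cO_{V,p}/\fa_t(v)$. By Lemma \ref{lem:basic}(1) applied to $v'$, together with \eqref{eq:projection},
\[
\ell(\cO_{V,p}/\fa_t(v))\ge\left(\frac{n-1}{A-\lambda}\right)^{n-1}\sum_{0\le j<t/\lambda}\frac{(t-j\lambda)^{n-1}}{(n-1)!}\ge\left(\frac{n-1}{A-\lambda}\right)^{n-1}\frac{t^n}{n!\,\lambda}.
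\]
Letting $t\to\infty$ completes the proof.
\end{proof}

\section{Log canonical thresholds on very general complete intersections}\label{sec:global}

Let $N=n+c$ and $S=\bC[x_0,\dots,x_N]$. In this section $X\subset\bP^N$ is defined by
\[
f_i=\sum_{|\alpha|=d_i}f_{i,\alpha}x^\alpha\qquad(1\le i\le c),
\]
where the $f_{i,\alpha}$ are algebraically independent over $\bQ$. Put $d=d_1\cdots d_c$.

Fix an arbitrary point $p\in X$. After permuting the coordinates we have $p=[1:p_1:\dots:p_N]$, and we set $u_b=x_b-p_bx_0$. Let $j$ be an integer with $c-1\le j\le n-2$. Consider linear forms
\[
\ell_i=\sum_{b=1}^Na_{ib}u_b\qquad(1\le i\le j)
\]
whose coefficients are algebraically independent over the field generated by the $f_{i,\alpha}$ and the $p_b$. Let $I=(f_1,\dots,f_c,\ell_1,\dots,\ell_j)$ and $R=S/I$. Then $V=\operatorname{Proj}R$ is a smooth variety of degree $d$ that contains $p$. We write
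\[
k=\dim V-1=n-j-1,\qquad\kappa=\begin{cases}2&\text{if }j=0,\\3&\text{if }j>0.\end{cases}
\]

\subsection{Derivations of the coordinate ring}
A derivation of $\bC$ acts on $S$ through the coefficients. We call a derivation of $R$ \emph{admissible} if it is homogeneous and is induced by a finite $S$-linear combination of the $\partial/\partial x_b$ and of derivations of $\bC$.

\begin{lem}\label{lem:fields}
There is a finite set $\Theta$ of admissible derivations of $R$, of degrees between $0$ and $\kappa-1$, with the following property. At each closed point of the affine cone over $V$ outside the line over $p$, every local vector field is a linear combination of elements of $\Theta$ with regular coefficients.
\end{lem}

\begin{proof}
Choose derivations $\delta_{i,\alpha}$ of $\bC$ that extend the partial derivatives $\partial/\partial f_{i,\alpha}$. Thus $\delta_{i,\alpha}f_i=x^\alpha$ and $\delta_{i,\alpha}f_{i'}=0$ for $i'\ne i$. Let $e_0,\dots,e_N$ be the unit multi-indices, and let $\Theta_0$ consist of the following derivations of $S$, for $0\le a,b\le N$:
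\begin{align*}
\eta_{ab}&=x_a\frac\partial{\partial x_b}-\sum_{i,\alpha}\alpha_bf_{i,\alpha}\,\delta_{i,\alpha-e_b+e_a},\\
\theta_{i,\beta,a,b}&=x_a\delta_{i,\beta+e_b}-x_b\delta_{i,\beta+e_a}\qquad(|\beta|=d_i-1).
\end{align*}
They have degrees $0$ and $1$ respectively, and they annihilate $f_1,\dots,f_c$.

Localize $S$ at a point of the cone over $V$ where $x_a\ne0$. A vector field on the cone is represented by some $\xi=\sum_bh_b\,\partial/\partial x_b$ with $\xi(I)\subset I$. We can write
\[
\xi-\sum_b\frac{h_b}{x_a}\eta_{ab}=\sum_{i,\alpha}c_{i,\alpha}\delta_{i,\alpha}.
\]
Applying both sides to $f_i$ gives $\sum_\alpha c_{i,\alpha}x^\alpha\in I$. Modulo the derivations $\theta_{i,\beta,a,b}$ we have $\delta_{i,\alpha}\equiv(x^\alpha/x_a^{d_i})\,\delta_{i,d_ie_a}$. It follows that there are regular functions $h_\theta$ such that
\begin{equation}\label{eq:generate}
\xi\equiv\sum_{\theta\in\Theta_0}h_\theta\theta
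\end{equation}
modulo derivations with image in $I$. If $j=0$ we may therefore take $\Theta=\Theta_0$.

Suppose that $j>0$. Choose derivations $\epsilon_{ib}$ of $\bC$ that annihilate all the $f_{i',\alpha}$ and $p_{b'}$ and extend $\partial/\partial a_{ib}$. Then $\epsilon_{ib}\ell_i=u_b$, and $\epsilon_{ib}$ annihilates the other generators of $I$. For $\theta\in\Theta_0$ and $1\le b\le N$ put
\[
\theta^{(b)}=u_b\theta-\sum_{i=1}^j\theta(\ell_i)\,\epsilon_{ib}.
\]
This derivation has degree $1$ or $2$. It annihilates all the generators of $I$, so it acts on $R$.

By \eqref{eq:generate} we have $\sum_\theta h_\theta\theta(\ell_i)\in I$, and therefore $u_b\xi\equiv\sum_\theta h_\theta\theta^{(b)}$. Outside the line over $p$ one of the $u_b$ is invertible. Hence we may take $\Theta=\{\theta^{(b)}\}$.
\end{proof}

\subsection{Removing the base locus}
If $g\in R_l$ and $v$ is centered at $p$, we write $v(g)=v(g/x_0^l)$.

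\begin{lem}\label{lem:system}
Let $0\ne s\in R_m$, and assume that $\mult_qs\le m$ for all but finitely many $q\in V$. Then there is a linear system $W\subset R_{\kappa m}$ with finite base locus such that
\[
v(g)\ge v(s)-m\lambda(v)
\]
for every $g\in W$ and every valuation $v=\ord_F$ over $V$ centered at $p$.
\end{lem}

\begin{proof}
Let $W$ be the part of degree $\kappa m$ of the ideal generated by the elements
\[
\theta_1\cdots\theta_ls,\qquad0\le l\le m,\quad\theta_i\in\Theta.
\]
These generators are homogeneous of degree at most $\kappa m$, so the base locus of $W$ is their common zero locus.

Let $q\ne p$ be a point with $\mu=\mult_qs\le m$, and let $\hat q$ be a point of the cone over it. There are local vector fields $\xi_1,\dots,\xi_\mu$ such that $\xi_1\cdots\xi_\mu s$ does not vanish at $\hat q$. By Lemma \ref{lem:fields} and the Leibniz rule, this function is a combination of the generators above with coefficients regular at $\hat q$. Hence $q$ is not a base point, and the base locus is finite.

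Now let $\theta\in\Theta$ have degree $e$. Then $\bar\theta=x_0^{-e}\theta$ induces a derivation of $\cO_{V,p}$ to which Lemma \ref{lem:semilinear} applies. For $g\in R_l$ we have
\[
\frac{\theta g}{x_0^{l+e}}=\bar\theta\Big(\frac g{x_0^l}\Big)+l\,\frac{\theta x_0}{x_0^{e+1}}\cdot\frac g{x_0^l}.
\]
It follows that $v(\theta g)\ge v(g)-\lambda(v)$. Applying this at most $m$ times gives the required inequality.
\end{proof}

\subsection{The main estimate}
Let $D\sim_\bQ H$ be an effective $\bQ$-divisor on $X$. A non-empty Zariski open subset of an affine space contains points whose coordinates are algebraically independent over any given countable field. So by Theorem \ref{thm:mult} and Lemma \ref{lem:cut}, we can choose $\ell_1,\dots,\ell_j$ successively in such a way that $D|_V$ is defined and
\begin{equation}\label{eq:finite}
\mult_q(D|_V)\le1\quad\text{for all but finitely many }q\in V.
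\end{equation}
This is where the assumption $j\ge c-1$ is used. We fix such a choice.

\begin{prop}\label{prop:key}
Assume that $t:=\lct_p(V;D|_V)^{-1}>1$. Then there is a number $x\in(0,1)$ such that
\begin{equation}\label{eq:key}
\frac tx\left(\frac{t-x}{1-x}\right)^k\le\Big(\frac\kappa k\Big)^kd.
\end{equation}
In particular, $t^{k+1}<(\kappa/k)^kd$.
\end{prop}

\begin{proof}
Write $D|_V=\frac1m(s=0)$ with $s\in R_m$. Let $v=\ord_F$ compute $\lct_p(V;D|_V)$, and put $A=A_V(v)$ and $T=v(s)/m=tA$. The center of $v$ contains $p$, and $(V,D|_V)$ is not log canonical along it. Hence $D|_V$ has multiplicity greater than $1$ along the center. By \eqref{eq:finite}, the center is $p$.

Put $\lambda=\lambda(v)$, so that $0<\lambda<A<T$. Take $W$ as in Lemma \ref{lem:system}, and let $g_1,\dots,g_k\in W$ be general. The base locus of $W$ is finite, so $s,g_1,\dots,g_k$ have only finitely many common zeros on $V$. One of these is $p$, because $v(g_i)\ge m(T-\lambda)>0$. B\'ezout's theorem, Lemma \ref{lem:basic}(2) and Proposition \ref{prop:volume} now give
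\[
d\cdot m(\kappa m)^k\ge\ell\big(\cO_{V,p}/(s,g_1,\dots,g_k)\big)\ge\frac1\lambda\left(\frac k{A-\lambda}\right)^k\cdot mT\cdot\big(m(T-\lambda)\big)^k.
\]
This is \eqref{eq:key} with $x=\lambda/A$. The last assertion holds because $\frac tx>t$ and $\frac{t-x}{1-x}>t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $D\sim_\bQ H$ be effective with $\lct(X;D)<1$, and let $p$ be a point at which the threshold is attained. We apply Proposition \ref{prop:key} with $c=1$ and $j=0$, so that $V=X$, $k=n-1$ and $\kappa=2$. It gives
\[
\lct(X;D)^{-n}<\Big(\frac2{n-1}\Big)^{n-1}d,
\]
which proves the lower bound.

A hyperplane section has threshold at most $1$. Since $h^0(X,mH)\sim dm^n/n!$, for every $p\in X$ and every $0<\mu<d^{1/n}$ there is an effective $D\sim_\bQ H$ with $\mult_pD\ge\mu$. Such a divisor has $\lct(X;D)\le n/\mu$, which proves the upper bound.

Finally, the convexity of $y\log y$ gives $(n/3)^n\le\left(\frac{n-1}2\right)^{n-1}$. So the two bounds differ by a factor of at most $3$, as stated in the introduction.
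\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
Let $\gamma\ge0$. By inversion of adjunction \cite[Theorem 7.5]{Kol97}, if $(V,\gamma D|_V)$ is log canonical at $p$, then so is
\begin{equation}\label{eq:pair}
\Big(X,\ \gamma D+\sum_{i=1}^j(\ell_i=0)\Big).
\end{equation}
In particular $\lct_p(V;D|_V)\le\lct_p(X;D)$. Part (1) therefore follows from Proposition \ref{prop:key} with $j=c-1$.

For (2), suppose that an exceptional divisor $F$ satisfies $A_X(F)-\ord_F(D)<1$. Then $D$ has multiplicity greater than $1$ along the center $Z$ of $F$ \cite[3.14.1]{Kol97}. Hence $\dim Z\le c-1$ by Theorem \ref{thm:mult}.

Let $p\in Z$ be a general point. On a log resolution of $(X,D)$ that contains $F$, take a component of the fiber of $F\to Z$ over $p$. It has codimension $\dim Z+1$ in the resolution, and it lies in no other exceptional divisor and in no component of the strict transform of $D$. The order of vanishing along it is a valuation centered at $p$, whose log discrepancy with respect to $(X,D)$ is
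\[
A_X(F)-\ord_F(D)+\dim Z<c.
\]
This valuation is at least $1$ on every hyperplane through $p$. So for $j=c$ and $\gamma=1$ the pair \eqref{eq:pair} is not log canonical at $p$, and neither is $(V,D|_V)$. Proposition \ref{prop:key} then gives $d>\left(\frac{n-c-1}3\right)^{n-c-1}$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seshadri}]
The upper bound holds for every polarized manifold of volume $d$. For the lower bound, let $1<\mu<d^{1/n}$ and choose a non-zero $s\in H^0(X,mH)$ with $\mult_ps\ge m\mu$. By Theorem \ref{thm:mult} we can apply Lemma \ref{lem:system} with $j=0$.

We have $\lambda(\ord_p)=1$. So the lemma gives a subsystem of $|2mH|$ with finite base locus whose members have multiplicity at least $m(\mu-1)$ at $p$. Intersecting an integral curve $C$ through $p$ with a general member gives $2\deg C\ge(\mu-1)\mult_pC$. Now let $\mu$ tend to $d^{1/n}$.
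\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Fano and Calabi--Yau complete intersections}

\begin{proof}[Proof of Corollary \ref{cor:fano}]
In both cases $\sum(d_i-1)\le n+1$. Since $d_i\le2^{d_i-1}$, we get $d\le2^{n+1}$. For $k=n-c\ge n/\log n$ we have
\[
(k-1)\log\frac{k-1}3\ge(1-o(1))\,n,
\]
and this exceeds $(n+1)\log2$ when $n$ is large. By Theorem \ref{thm:ci}, a very general $X$ has $\lct(X;|H|_\bQ)=1$, and $(X,D)$ is canonical for all effective $D\sim_\bQ H$.

In a family of Fano varieties the function $\min\{\alpha,1\}$ is constructible \cite[Theorem 1.1]{BLX22}. So in the Fano case the equality $\alpha(X)=1$ holds on a dense Zariski open set. This proves (1).

Now consider smooth Fano varieties of dimension at least $3$ whose Picard group is generated by the canonical class, and on which $(X,D)$ is canonical for every effective $D\sim_\bQ-K_X$. By \cite[Theorem 1]{Puk05}, any product of such varieties is birationally superrigid. Together with the Lefschetz theorem, this proves (2).
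\end{proof}

\subsection{Sharpness of Tian's criterion}

\begin{prop}\label{prop:cy}
Let $n\ge5$, and let $Y\subset\bP^{n-1}$ be a very general hypersurface of degree $n$. Then $\lct(Y;|H|_\bQ)\ge\frac{n-1}n$. If $n\ge7$, then $\lct(Y;|H|_\bQ)=1$.
\end{prop}

\begin{proof}
For $n\ge7$ we have $n\le\left(\frac{n-3}2\right)^{n-3}$, so Theorem \ref{thm:main} applies. For $n=6$ the same theorem gives the lower bound $\sqrt3/2$, which is greater than $5/6$.

Let $n=5$. We use \eqref{eq:key} with $k=\kappa=2$ and $d=5$. Its left hand side increases with $t$. So if $t>5/4$, then $(5-4x)^2\le64x(1-x)^2$ for some $x\in(0,1)$. With $y=\sqrt x$ this reads $8y^3-4y^2-8y+5\le0$. However,
\[
8y^3-4y^2-8y+5=\tfrac12(4y-3)^2(y+1)+\tfrac12(1-y)>0
\]
for $0<y<1$. Hence $t\le5/4$ for every $D$ and $p$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
For $n=4$ and $n\ge7$ this is \cite[Theorem 1.3]{LZ22}. The example given there is
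\[
X=\big(x_0f(x_1,\dots,x_n)+g(x_1,\dots,x_{n+1})=0\big),
\]
where $f$ and $g$ are general forms of degrees $n$ and $n+1$. In the proof (\cite[Section 5.1]{LZ22}), the restriction on $n$ is used only to know that $Y=(f=0)\subset\bP^{n-1}$ satisfies $\lct(Y;|H|_\bQ)\ge\frac{n-1}n$. For $n=5,6$ this inequality holds for very general $f$ by Proposition \ref{prop:cy}, so the same example works in these dimensions.
\end{proof}

\end{document}
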